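\documentclass[12pt,twoside]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm, a4}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Theo]{Definition}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}

\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\HH{{\mathbb H}}
\def\SL{{SL_{2}(\mathbb R)}}
\def\Aff{\mathrm{Aff}}
\def\tr{\mathrm{tr}}
\def\hgt{\mathrm{ht}}
\def\cC{{\mathcal C}}

\title{Rational points of cubic Veech surfaces have stabilizers of the first kind.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that for every Veech surface with cubic trace field, the two non-trivial Galois conjugates of the Veech group are jointly dense in $\SL^2$. In particular the Veech group contains a Salem element, as A.~Avila and V.~Delecroix suggested it might. We deduce that every finite set of points with coordinates in the trace field has a stabilizer of the first kind, whether or not these are connection points, and that the affine group has finitely many orbits on tuples of such points of given length and denominator. Our results apply to the central points of the double heptagon, nonagon and hendecagon, whose stabilizers are infinitely generated.
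\end{abstract}

\section{Introduction and statement of the results.}

A Veech surface is a translation surface whose Veech group, the group of derivatives of its affine diffeomorphisms, is a lattice in $\SL$. What is known about the arithmetic of such a surface depends sharply on the degree of its trace field $K$. When $K$ is quadratic, C.~McMullen \cite{Mc03} proved that all directions with slope in $K$ are periodic. Every nonsingular point with coordinates in $K$ is then a \emph{connection point}: each separatrix through it ends at a singularity. P.~Hubert and T.~Schmidt \cite{HS04} introduced connection points because their stabilizers are Fuchsian groups of the first kind, and hence are infinitely generated unless the point has a finite orbit. A second consequence of the quadratic hypothesis is that the Veech group contains a \emph{Salem element}, that is a hyperbolic matrix all of whose other Galois conjugates are elliptic. A.~Avila and V.~Delecroix \cite{AD16} used such elements to produce many directions which are not weakly mixing.

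Already in degree three, directions with slope in $K$ need not be periodic \cite{AS09,HMTY}. J.~Boulanger \cite{Bo20} showed that the central points of the double heptagon and of the double nonagon are not connection points, so that the argument of Hubert and Schmidt says nothing about their stabilizers. He extended this to all double $n$-gons with $n\geq 7$ odd in \cite{Bo25}. As for Salem elements, Avila and Delecroix found some by computer for the regular polygons with at most $16$ sides. They suggested that their theorem might apply to all non-arithmetic Veech surfaces.

In this paper we show that both conclusions, the one on Salem elements and the one on stabilizers, hold for \emph{every} Veech surface with cubic trace field. The proofs do not use periodic directions.

\begin{Theo}\label{ThDense}
Let $X$ be a Veech surface with cubic trace field $K$, and let $\sigma_1,\sigma_2$ be the non-trivial embeddings of $K$. The image of the Veech group under $\gamma\mapsto(\gamma^{\sigma_1},\gamma^{\sigma_2})$ is dense in $\SL\times\SL$. In particular, the Veech group contains a Salem element.
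\end{Theo}

By \cite{AD16}, if a non-arithmetic Veech surface has a Salem element, then the directions whose flow is not topologically weakly mixing form a set of positive Hausdorff dimension. So this holds whenever the trace field is cubic.

Let us call a point \emph{rational} if its coordinates lie in the trace field, and write $X_N$ for the set of rational points with denominator dividing $N$ (see Definition \ref{DefRat}). For a finite set $E\subset X$, let $SL(X,E)$ be the group of derivatives of the affine diffeomorphisms preserving $E$.

\begin{Theo}\label{ThKind}
Let $X$ be a Veech surface with cubic trace field, and let $E\subset X$ be finite.
\begin{enumerate}
\item[(i)] If all points of $E$ are rational, then $SL(X,E)$ is of the first kind. It is a lattice if all points of $E$ are periodic, and it is infinitely generated otherwise.
\item[(ii)] If some point of $E$ is not rational, then $SL(X,E)$ has no hyperbolic element.
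\end{enumerate}
\end{Theo}

Thus a point is rational if and only if it is fixed by an affine pseudo-Anosov map. Moreover, marking points on these surfaces never produces a cyclic hyperbolic Veech group, nor a non-elementary one of the second kind. The existence of such Veech groups is asked in \cite{HMSZ}. We derive Theorem \ref{ThKind} from the following finiteness statement, in which each $X_N$ is an infinite, dense subset of the surface.

\begin{Theo}\label{ThOrb}
Let $X$ be a Veech surface with cubic trace field. For all $N,k\geq 1$, the affine group of $X$ has finitely many orbits on $(X_N)^k$.
\end{Theo}

The degree only enters through the sum $\Lambda(X)$ of the Lyapunov exponents of the non-trivial Galois conjugates. Density in the product of these conjugates, Theorem \ref{ThKind} and Theorem \ref{ThOrb} are proved for all non-arithmetic Veech surfaces with $\Lambda(X)<2$. This is automatic in degree two and three, and it also holds for the double hendecagon, whose trace field has degree five.

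\begin{Theo}\label{ThCentral}
Let $n\in\{7,9,11\}$. The stabilizer of a central point of the double $n$-gon is infinitely generated, and the saddle connections through this point have a dense set of directions. The unfolding of the triangle with angles $\big(\frac{2\pi}{n},\frac{(n-2)\pi}{2n},\frac{(n-2)\pi}{2n}\big)$ has an infinitely generated Veech group.
\end{Theo}

For these three surfaces, Salem elements already appear in the tables of \cite{AD16}. The point of Theorem \ref{ThDense} is that it requires no knowledge of the group. We do not settle the conjecture of \cite{HMTY,Bo20} on the trace field directions of the double heptagon, and we do not treat arbitrary degree. Section \ref{Last} explains what is missing.

\section{Background}

Throughout, $X$ is a compact non-arithmetic Veech surface. We write $\Aff(X)$ for its group of orientation preserving affine diffeomorphisms, and $SL(X)$ for its Veech group. The derivative $D:\Aff(X)\to SL(X)$ has finite kernel, and $SL(X)$ is a non-uniform lattice \cite{Ve89}. Such a lattice is virtually free, and free groups lift to $\Aff(X)$. We may therefore fix a finite index subgroup
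\[ F\subset \Aff(X) \]
which is free of finite rank at least $2$, and on which $D$ is injective. We identify $F$ with its image in $\SL$. A point of $X$ is \emph{periodic} if its $\Aff(X)$-orbit is finite. A Fuchsian group is \emph{of the first kind} if its limit set is the whole circle. Such a group is finitely generated if and only if it is a lattice.

\paragraph{Trace field}
Let $K$ be the field generated by the traces of $SL(X)$. Let $M\subset\RR^2$ be the finitely generated group spanned by the holonomies of paths between singularities.

\begin{Theo}[\cite{KS00}, {\cite[\S 9]{Mc03}}, \cite{HL06}]\label{Field}
The field $K$ is a totally real number field, and it is generated by the trace of any hyperbolic element of $SL(X)$. The $\QQ$-span of $M$ is a $K$-vector space of dimension two.
\end{Theo}

After a linear change of coordinates, we assume that $M$ spans $K^2$. Then $SL(X)\subset SL_2(K)$. Let $S_X$ be the set of embeddings $K\to\RR$ other than the inclusion. It has $r=[K:\QQ]-1\geq 1$ elements. For $S\subset S_X$ non-empty, we embed $F$ in
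\[ G_S=\prod_{\sigma\in S}\SL \qquad\text{by}\qquad \gamma\mapsto(\gamma^\sigma)_{\sigma\in S}. \]
Each coordinate of this map is injective.

\begin{Def}\label{DefRat}
For $P\in X$, let $[P]\in\RR^2/M$ be the class of the holonomy of a path from a singularity to $P$. The point $P$ is \emph{rational} if $[P]\in K^2/M$. We set $X_N=\{P\in X: N[P]=0\}$.
\end{Def}

We have $[\phi(P)]=D\phi\,[P]$ for $\phi\in\Aff(X)$, so each $X_N$ is invariant. It is dense in $X$ because $M$ is dense in $\RR^2$. Every finite set of rational points lies in some $X_N$.

\paragraph{Lyapunov exponents}
The Galois conjugates of the tautological plane are in direct sum in $H^1(X,\RR)$, and $F$ acts on them through the representations $\gamma\mapsto\gamma^\sigma$ (see \cite{Mo06} or \cite[\S 2]{AD16}). For each $\sigma$, the Hodge norm gives a continuous family of norms $\|\cdot\|_g$ on $\RR^2$, indexed by $g\in\SL$, such that $\|\gamma^\sigma v\|_{\gamma g}=\|v\|_g$. Put $a_t=\mathrm{diag}(e^t,e^{-t})$. The Lyapunov exponent $\lambda_\sigma\geq0$ is defined by
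\begin{equation}\label{Lyap}
\lambda_\sigma=\lim_{t\to\infty}\frac1t\log\max_{v\neq0}\frac{\|v\|_{ga_t}}{\|v\|_g}\qquad\text{for almost every } g.
\end{equation}
The top exponent $1$ of the Kontsevich--Zorich cocycle is carried by the tautological plane, and it is simple. This gives:

\begin{Theo}[\cite{Fo02}]\label{Gap}
For every $\sigma\in S_X$, we have $\lambda_\sigma<1$.
\end{Theo}

We set $\Lambda(X)=\sum_{\sigma\in S_X}\lambda_\sigma$. If $[K:\QQ]\leq3$, then $\Lambda(X)<2$.

\paragraph{Hyperbolic plane}
Let $o=i\in\HH$, and put
\[ \ell_\sigma(\gamma)=d_\HH(o,\gamma^\sigma o)=2\log\|\gamma^\sigma\|. \]
We call \emph{length function} any map $L:F\to[0,\infty)$ such that $L(g^{-1})=L(g)$ and $L(gg')\leq L(g)+L(g')$. The $\ell_\sigma$ are length functions. Comparing areas gives a constant $C_0$ such that
\begin{equation}\label{Cells}
\begin{gathered}
\text{a ball of radius $a$ in $\HH$ can be partitioned}\\
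\text{into at most $C_0e^{a}$ cells of diameter at most $1$.}
\end{gathered}
\end{equation}

\section{Galois conjugates of the Veech group}\label{Conj}

In this section we prove Theorem \ref{ThDense}, in the following more precise form.

\begin{Theo}\label{Dense}
Let $S\subset S_X$ be non-empty, and assume that $\sum_{\sigma\in S}\lambda_\sigma<2$. Then $F$ is dense in $G_S$.
\end{Theo}

We first reduce it to a counting problem. Set
\[ B_S=\{\gamma\in F:\ \ell_\sigma(\gamma)\leq 1\text{ for all }\sigma\in S\},\qquad Z_S(s)=\sum_{\gamma\in F}\exp\Big(-s\sum_{\sigma\in S}\ell_\sigma(\gamma)\Big). \]

\begin{Lem}\label{Closure}
Let $H$ be a non-cyclic subgroup of $F$. If $H\cap B_S$ is infinite, then $H$ is dense in $G_S$.
\end{Lem}

\begin{proof}
The closure $\overline H$ of $H$ in $G_S$ is not discrete. Its Lie algebra is therefore a non-zero $H$-invariant subspace of $\bigoplus_{\sigma\in S}\mathfrak{sl}_2(\RR)$. The Fuchsian group $H$ is free and non-abelian, so it is Zariski dense in $SL_2$, and each summand is an irreducible $H$-module. If $\gamma\in H$ is hyperbolic, its trace on the summand indexed by $\sigma$ is $\sigma(\tr(\gamma^2))+1$. These numbers are distinct by Theorem \ref{Field}, so the summands are pairwise non-isomorphic.

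It follows that the identity component of $\overline H$ is $G_{S'}$ for some non-empty $S'\subset S$. It is open in $\overline H$, so it contains some $\gamma\neq1$ of $H$. Since $\gamma^\sigma\neq1$ for all $\sigma$, we must have $S'=S$.
\end{proof}

\begin{Lem}\label{Series}
(a) If $Z_S(s)=\infty$ for some $s>1$, then $B_S$ is infinite.

\noindent (b) If $s>0$ and $s\sum_{\sigma\in S}\lambda_\sigma<1$, then $Z_S(s)=\infty$.
\end{Lem}

\begin{proof}
(a) If $\gamma_1^\sigma o$ and $\gamma_2^\sigma o$ lie in the same cell for each $\sigma\in S$, then $\gamma_1^{-1}\gamma_2\in B_S$. Suppose that $B_S$ is finite. By (\ref{Cells}), the number of $\gamma$ with $\ell_\sigma(\gamma)\leq n_\sigma$ for all $\sigma\in S$ is then $O(e^{\sum n_\sigma})$. So $Z_S(s)$ converges for $s>1$.

(b) Normalize the Haar measure so that $F\backslash\SL$ has mass $1$. Choose a relatively compact measurable set $\Omega\subset\SL$ of measure at least $3/4$ which injects in this quotient. For each $t$, the set of $g\in\Omega$ such that $ga_t\in\gamma\Omega$ for some $\gamma\in F$ has measure at least $1/2$. For such $g$ and $\gamma$, the maximum in (\ref{Lyap}) equals $\|\gamma^\sigma\|$ up to a bounded factor. Fix $\varepsilon>0$. For $t$ large, we obtain a set of $g$ of measure at least $1/4$ for which the corresponding $\gamma$ satisfies
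\begin{equation}\label{Typical}
\sum_{\sigma\in S}\ell_\sigma(\gamma)\leq 2t\Big(\varepsilon+\sum_{\sigma\in S}\lambda_\sigma\Big).
\end{equation}
On a hyperbolic circle of radius $2t$, a set of bounded diameter subtends an angle $O(e^{-2t})$. So a given $\gamma$ corresponds to a set of $g$ of measure $O(e^{-2t})$. The number of $\gamma$ satisfying (\ref{Typical}) is thus at least a constant times $e^{2t}$. For $\varepsilon$ small, their contribution to $Z_S(s)$ tends to infinity with $t$.
\end{proof}

These two lemmas prove Theorem \ref{Dense} when the sum of the exponents is less than $1$. In particular, by Theorem \ref{Gap},
\begin{equation}\label{Single}
B_{\{\sigma\}}\text{ is infinite for every }\sigma\in S_X.
\end{equation}
To reach the bound $2$, we must replace $s>1$ by $s>1/2$ in part (a). We do this one factor at a time, using (\ref{Single}) and the freeness of $F$.

\begin{Prop}\label{Key}
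Let $\sigma\in S_X$, and write $\ell=\ell_\sigma$ and $B=B_{\{\sigma\}}$. Let $L$ be a length function such that
\[ \sum_{g\in F}e^{-s\ell(g)-L(g)}=\infty\quad\text{for some } s>1/2. \]
Then $\sum_{g\in B}e^{-\theta L(g)}=\infty$ for every $\theta<1$.
\end{Prop}

The proof combines two classical ideas. We count pairs of words with nearby images, as in the study of return probabilities going back to H.~Kesten \cite{Ke59}. We also concatenate families of words with different growth, as in J.-F.~Quint's proof that the growth indicator is concave \cite{Qu02}.

Fix $\ell$ and $L$, as well as a basis $x,y,\dots$ of $F$. Elements of $F$ are viewed as reduced words.

\begin{Def}
A \emph{code} is a finite non-empty set of reduced words which all begin and end with the letter $x$, and none of which is a prefix of another. A finite non-empty subset of $F$ has \emph{type} $(h,a,b)$ if it has at least $e^h$ elements, and all of them satisfy $\ell\leq a$ and $L\leq b$.
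\end{Def}

If $\cC$ and $\cC'$ are codes, the products $uu'$ with $u\in\cC$ and $u'\in\cC'$ involve no cancellation, are pairwise distinct, and form a code $\cC\cC'$. Types add under this operation.

\begin{Lem}\label{MakeCode}
There is a constant $c>0$ with the following property. If some subset of $F$ has type $(h,a,b)$, then some code has type $(h-c,a+c,b+c)$.
\end{Lem}

\begin{proof}
Replace each word $g$ of the subset by $xyg$ or $xy^{-1}g$, choosing one which is reduced. This gives a set $W$ of the same cardinality. The prefixes of the words of $W$ form a finite rooted tree $T$, whose leaves belong to $W$. A finite rooted tree has more leaves than vertices with two or more children. Hence at least half of the words $w\in W$ have at most one child in $T$.

For each such $w$, there are at least three letters $e$ with $we$ reduced. We can choose one with $we\notin T$ and $e\neq x^{-1}$. The word $wex$ is reduced, and $w$ is the longest prefix lying in $T$ of any word which begins with $wex$. So the words $wex$ form a code. We have lost at most half of the words, and added four letters to each.
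\end{proof}

Let $\tau\in[0,\infty]$ be the abscissa of convergence of $\sum_{g\in B}e^{-tL(g)}$.

\begin{Lem}\label{Collide}
Assume that $\tau<\infty$. If a code has type $(h,a,b)$ with $h>a$, then $h\leq \frac a2+\tau b$.
\end{Lem}

\begin{proof}
Let $\cC$ be the code, and let $m\geq e^h$ be its cardinality. For $j\geq1$, let $p_j$ be the number of pairs $(u,v)\in\cC^j\times\cC^j$ whose first factors are different and such that $u^{-1}v\in B$. Put $p_0=1$.

The $m^n$ points $u^\sigma o$, $u\in\cC^n$, lie in a ball of radius $na$. By (\ref{Cells}) and the Cauchy--Schwarz inequality, at least $m^{2n}/(C_0e^{na})$ pairs $(u,v)\in\cC^n\times\cC^n$ satisfy $u^{-1}v\in B$. Sorting them by their number $n-j$ of common initial factors, and dividing by $m^n$, we get
\begin{equation}\label{CS}
(me^{-a})^n\leq C_0\sum_{j=0}^n p_j\,m^{-j}.
\end{equation}

We now bound $p_j$. Let $(u,v)$ be a pair counted by $p_j$, with first factors $u_1\neq v_1$. Neither of these is a prefix of the other. So the only cancellation in $u^{-1}v$ is that of their longest common prefix. Hence $(u,v)$ is determined by the reduced word $u^{-1}v$, the pair $(u_1,v_1)$, and the position in this word at which the cancellation took place. The map $(u,v)\mapsto u^{-1}v$ is therefore $O(j)$-to-one, with a constant depending on $\cC$.

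Its values are elements of $B$ with $L\leq 2jb$. For any fixed $t>\tau$, there are $O(e^{2jtb})$ such elements. Thus $p_j=O(je^{2jtb})$, and taking $n$-th roots in (\ref{CS}) gives
\[ me^{-a}\leq\max\big(1,\ e^{2tb}/m\big). \]
The left-hand side is larger than $1$, because $h>a$. So $m^2\leq e^{a+2tb}$, and we let $t$ tend to $\tau$.
\end{proof}

The remaining step is to get rid of the condition $h>a$. For this we pad a given code with elements of $B$, which contribute to $h$ but hardly to $a$.

\begin{proof}[Proof of Proposition \ref{Key}]
We must show that $\tau\geq1$. Suppose that $\tau<1$.

\emph{Step 1: $\tau>0$.} By (\ref{Single}), we may take more than $e^{1+2c}$ elements of $B$. Lemma \ref{MakeCode} turns them into a code of type $(h,a,b)$ with $a=1+c<h$. By Lemma \ref{Collide}, $\tau b\geq h-a/2>0$.

\emph{Step 2: for every $\eta>0$, there is a code $\cC_0$ of type $(h_0,a_0,b_0)$ with}
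\[ h_0>0,\qquad a_0\leq\eta h_0,\qquad \tau b_0\leq(1+\eta)h_0. \]
Let $\nu(b)$ be the number of $g\in B$ with $L(g)\leq b$. Since $0<\tau<\infty$, it is finite, and $b^{-1}\log\nu(b)\to\tau$ along some sequence $b\to\infty$. Lemma \ref{MakeCode} gives codes of type $(\log\nu(b)-c,\,1+c,\,b+c)$. They satisfy the three inequalities far enough along the sequence.

\emph{Step 3: there is a code $\cC_1$ of type $(h_1,a_1,b_1)$ with}
\[ a_1>0,\qquad \delta:=h_1-\frac{a_1}{2}-\tau b_1>0. \]
Otherwise, Lemma \ref{MakeCode} would show that the number of $g\in F$ with $\ell(g)\leq a$ and $L(g)\leq b$ is $O(e^{a/2+\tau b})$. As $s>1/2$ and $\tau<1$, the series $\sum e^{-s\ell(g)-L(g)}$ would then converge.

\emph{Step 4.} Choose $0<\eta<1/2$ with $6\eta a_1<\delta$, and take $\cC_0$ from Step 2. Choose positive integers $p,q$ such that $2qa_1<ph_0<3qa_1$. The code $\cC_0^p\cC_1^q$ has type $(h,a,b)=p(h_0,a_0,b_0)+q(h_1,a_1,b_1)$. Since $h_1>0$, we have
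\[ h-a\geq(1-\eta)ph_0-qa_1>0. \]
On the other hand,
\[ h-\frac a2-\tau b\ \geq\ q\delta-2\eta\, ph_0\ \geq\ q(\delta-6\eta a_1)\ >\ 0. \]
This contradicts Lemma \ref{Collide}.
\end{proof}

\begin{Cor}\label{Half}
If $Z_S(s)=\infty$ for some $s>1/2$, then $F$ is dense in $G_S$.
\end{Cor}

\begin{proof}
We may assume that $s<1$. Let $\ell_1,\dots,\ell_k$ be the functions $\ell_\sigma$, $\sigma\in S$. Choose $0<\theta<1$ with $\theta^ks>1/2$. We claim that for $0\leq j\leq k$,
\[ \sum_{g\in F}\exp\Big(-2\theta^j\sum_{i\leq j}\ell_i(g)-s\theta^j\sum_{i>j}\ell_i(g)\Big)=\infty. \]
For $j=0$ this is the hypothesis. If it holds for some $j<k$, we apply Proposition \ref{Key} to $\ell=\ell_{j+1}$, with the exponent $s\theta^j>1/2$ and the length function
\[ L=2\theta^j\sum_{i\leq j}\ell_i+s\theta^j\sum_{i>j+1}\ell_i. \]
We find that $\sum e^{-\theta L}$ diverges on the set where $\ell_{j+1}\leq1$. On this set, the factor $\exp(-2\theta^{j+1}\ell_{j+1})$ is bounded below. So the claim holds for $j+1$.

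For $j=k$ we obtain $Z_S(2\theta^k)=\infty$, and $2\theta^k>1$. We conclude by Lemmas \ref{Series}(a) and \ref{Closure}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Dense} and \ref{ThDense}]
If $\sum_{\sigma\in S}\lambda_\sigma<2$, then Lemma \ref{Series}(b) applies to some $s>1/2$, and Corollary \ref{Half} gives Theorem \ref{Dense}. In the cubic case we may take $S=S_X$, by Theorem \ref{Gap}.

Whenever $F$ is dense in $G_{S_X}$, some $\gamma\in F$ satisfies $|\tr(\gamma^\sigma)|<2$ for all $\sigma\in S_X$. Its trace is not $\pm2$, and it is not elliptic since $F$ is discrete and torsion-free. So it is a Salem element.
\end{proof}

\section{Rational points}\label{Points}

We now turn to the action of the affine group on the surface. In this section, a subgroup of $F$ is called \emph{dense} if it is dense in $G_{S_X}$. The only assumption used for Theorems \ref{ThKind} and \ref{ThOrb} is that $F$ is dense. By Theorem \ref{Dense}, this holds when $\Lambda(X)<2$.

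Fix a triangulation of $X$ by saddle connections. Choose a corner of each open triangle and an end of each open edge. For $P$ in such a triangle or edge, let $z(P)\in\RR^2$ be the vector from the chosen corner or end to $P$. Put $z=0$ at the singularities. The map $z$ is bounded, its fibres have bounded cardinality, and $z(P)$ represents $[P]$.

For $v\in K^2$, write $v'=(v^\sigma)_{\sigma\in S_X}\in(\RR^2)^r$. We equip $(\RR^2)^r$ with the maximum of the Euclidean norms of the factors. The \emph{height} of a rational point is $\hgt(P)=|z(P)'|$.

\begin{Lem}\label{Height}
(a) For fixed $N$ and for $R\geq1$, the number of points of $X_N$ of height at most $R$ is $O(R^{2r})$.

\noindent (b) For each $\gamma\in F$, there is a constant $C_\gamma$ such that $\hgt(\gamma P)\leq|(\gamma z(P))'|+C_\gamma$ for all rational points $P$.
\end{Lem}

\begin{proof}
(a) The map $v\mapsto(v,v')$ sends $\frac1NM$ to a lattice of $\RR^2\times(\RR^2)^r$. We are counting lattice points with $v$ bounded and $|v'|\leq R$.

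(b) The triangulation and its preimage under $\gamma$ have a common subdivision into finitely many polygons, segments and points. On each of them, $z(\gamma P)-\gamma z(P)$ is constant. So this difference takes finitely many values, all in $M$.
\end{proof}

The next lemma is a descent on the height. For a descent of this kind on L-shaped surfaces of genus two, see R.~Lehnert \cite{Le14}.

\begin{Lem}\label{Descent}
A dense subgroup $H$ has finitely many orbits on $X_N$.
\end{Lem}

\begin{proof}
Each unit vector of $(\RR^2)^r$ is sent to a vector of norm less than $1/2$ by some element of $G_{S_X}$, and hence by some element of $H$. By compactness, finitely many elements of $H$ suffice for the whole unit sphere. By Lemma \ref{Height}(b), there is thus a constant $C$ such that every rational point $P$ has an image $\gamma P$, $\gamma\in H$, with $\hgt(\gamma P)\leq\frac12\hgt(P)+C$. Iterating, we see that every orbit contains a point of height at most $2C+1$. There are finitely many such points in $X_N$.
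\end{proof}

\begin{Lem}\label{Stab}
If $H$ is dense and $P$ is rational, then the stabilizer $H_P$ of $P$ in $H$ is dense.
\end{Lem}

\begin{proof}
Choose $N$ with $P\in X_N$, and $\kappa>1$ with $\kappa^{4r}<2$. By density, there are non-commuting elements $\alpha,\beta\in H$ such that $\|\alpha^\sigma\|,\|\beta^\sigma\|\leq\kappa$ for all $\sigma\in S_X$. As $F$ is free, they form a basis of a free group of rank two.

Consider the $2^n$ positive words $w$ of length $n$ in $\alpha$ and $\beta$. By Lemma \ref{Height}(b), $\hgt(wP)=O(n\kappa^n)$. So $wP$ takes $O(n^{2r}\kappa^{2rn})$ values. Moreover $\ell_\sigma(w)\leq2n\log\kappa$, so by (\ref{Cells}) the point $(w^\sigma o)_\sigma\in\HH^r$ lies in one of $O(\kappa^{2rn})$ products of cells. Since $\kappa^{4r}<2$, there is a set of exponentially many words which share both the point $wP$ and the product of cells.

Fix a word $w_0$ in this set. The elements $w_0^{-1}w$ belong to $H_P\cap B_{S_X}$, which is therefore infinite. They have length at most $2n$ in $\alpha^{\pm1},\beta^{\pm1}$, whereas a cyclic subgroup of $\langle\alpha,\beta\rangle$ has at most $4n+1$ such elements. So $H_P$ is not cyclic, and Lemma \ref{Closure} applies.
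\end{proof}

Theorem \ref{ThOrb} follows from the case $H=F$ of the next statement.

\begin{Prop}\label{Tuples}
Let $H$ be a dense subgroup, and let $N,k\geq1$. Then $H$ has finitely many orbits on $(X_N)^k$, and all stabilizers of this action are dense.
\end{Prop}

\begin{proof}
The assertion on stabilizers follows by applying Lemma \ref{Stab} $k$ times. For the orbits we argue by induction on $k$, starting from Lemma \ref{Descent}. The orbits in $(X_N)^{k+1}$ lying over the orbit of a given $k$-tuple correspond to the orbits of its stabilizer on $X_N$. There are finitely many of these, again by Lemma \ref{Descent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThKind}]
(i) Order the points of $E$ to get an element of some $(X_N)^k$, and let $H$ be its stabilizer in $F$. By Proposition \ref{Tuples}, $H$ is dense, and so it has finitely many orbits on $(X_N)^k$. In particular it has finitely many orbits on $F/H$. In other words, $F$ is a finite union of double cosets $HgH$.

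Being dense, $H$ is non-elementary. Let $\mathcal K\subset\HH$ be the convex hull of its limit set. The distance from $\mathcal K$ to $g\mathcal K$ only depends on $HgH$, so it is bounded for $g\in F$. Suppose that the limit set is not the whole circle. As $F$ is a lattice, it contains a hyperbolic element $g$ with both fixed points outside this limit set. The images of the limit set under $g^n$ then shrink to the attracting fixed point of $g$. So the distance from $\mathcal K$ to $g^n\mathcal K$ tends to infinity, a contradiction.

Hence $H$ is of the first kind, and so is $SL(X,E)$. We conclude as in \cite{HS04,Mc03}. This group is finitely generated if and only if it is a lattice, that is if and only if it has finite index in $SL(X)$. This means that every point of $E$ has a finite orbit.

(ii) If an affine map with hyperbolic derivative preserves $E$, one of its powers $\phi$ fixes each $P\in E$. Then $(D\phi-I)z(P)\in M$. Since $D\phi-I\in GL_2(K)$, the point $P$ is rational.
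\end{proof}

\begin{Rema}\label{Covers}
Let $Y\to X$ be a translation covering such that the singularities of $Y$ are exactly the preimages of $E$ and of the singularities of $X$. Then $SL(Y)$ is commensurable with $SL(X,E)$, by \cite{GJ00,Vo96}. Now $X_1$ is infinite and has finitely many orbits, so all but finitely many of its points are non-periodic. Branching over two of them, we see that every Veech surface with cubic trace field has a double cover whose Veech group is infinitely generated.
\end{Rema}

\begin{proof}[Proof of Theorem \ref{ThCentral}]
For $n=7$ and $n=9$, the trace field is cubic. The double hendecagon lies in the hyperelliptic component of $\mathcal H(2g-2)$ with $g=5$. There, the non-negative Lyapunov exponents add up to $g^2/(2g-1)=25/9$ \cite{EKZ}. Removing the tautological exponent, we get $\Lambda(X)\leq16/9<2$. So $F$ is dense in all three cases, and the conclusions of Theorem \ref{ThKind} hold.

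The central points are rational, since they are barycenters of vertices. By \cite{ASZ}, the periodic points of the double $n$-gon are fixed by the hyperelliptic involution. This involution exchanges the central points, so they are not periodic. Hence $SL(X,E)$ is infinitely generated and of the first kind when $E$ consists of one or both central points.

The line from a vertex through the center of the first polygon crosses the opposite side at its midpoint, and ends at a vertex of the second polygon. It is a saddle connection through both central points. A group of the first kind acts minimally on the circle, so the images of this saddle connection under the stabilizer have a dense set of directions.

Finally, joining the centers to the vertices cuts the double $n$-gon into $2n$ copies of the triangle in the statement. Adjacent copies are mirror images, and no two copies are translates. The unfolding consists of $4n$ copies. Sending each of them to its translate defines a double cover of the double $n$-gon, branched exactly over the two central points. We conclude by Remark \ref{Covers}.
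\end{proof}

\section{Further directions}\label{Last}

For a trace field of arbitrary degree, Theorem \ref{Dense} shows that any two non-trivial conjugates of the Veech group are jointly dense. For all the conjugates together, our arguments give the following criterion.

\begin{Prop}
For a non-arithmetic Veech surface $X$, the following are equivalent:
\begin{enumerate}
\item[(i)] $F$ is dense in $G_{S_X}$;
\item[(ii)] $SL(X)$ contains a Salem element;
\item[(iii)] $Z_{S_X}(s)=\infty$ for some $s>1/2$.
\end{enumerate}
If they hold, then so do the conclusions of Theorems \ref{ThKind} and \ref{ThOrb}. If they fail, there is a set $S\subset S_X$ with at least three elements such that $F$ is discrete in $G_S$, and dense in $G_{S'}$ for every non-empty $S'\subsetneq S$.
\end{Prop}

\begin{proof}
We saw at the end of Section \ref{Conj} that (i) implies (ii). The powers of a Salem element are bounded in $G_{S_X}$, and infinitely many of them lie in $F$, so (ii) implies (iii). Corollary \ref{Half} shows that (iii) implies (i), and Section \ref{Points} only uses (i).

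If (i) fails, take a minimal non-empty $S$ such that $F$ is not dense in $G_S$. By Lemma \ref{Closure}, $B_S$ is finite, so $F$ is discrete in $G_S$. By Theorems \ref{Gap} and \ref{Dense}, $S$ has at least three elements.
\end{proof}

D.~Fisher, M.~Mj and W.~van Limbeek ask whether a discrete subgroup of a product of two semisimple groups, with both projections dense, must be an irreducible lattice \cite[Question 1.6]{FMvL}. An irreducible lattice in higher rank is never free. So a positive answer would extend our theorems to all non-arithmetic Veech surfaces. Conversely, if some $SL(X,E)$ contained a hyperbolic element without being of the first kind, the answer would be negative. We do not know which way this goes. Avila and Delecroix report that they found no Salem element for the double $17$-gon.

Finally, the conjecture of \cite{HMTY,Bo20} says that on the double heptagon and the double nonagon, every direction with slope in $K$ has an infinite stabilizer. Theorem \ref{ThKind} is the corresponding statement for points. Our proof does not transfer to directions. The vector $z(P)$ stays bounded on the compact surface, so the height of a point only involves the other Galois conjugates, and we are free to choose words on which these grow slowly. The height of a direction also involves the identity embedding, where contraction forces the word given by the gcd algorithm.

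\end{document}
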